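# The inhomogeneous zero-one law, and Khintchine's theorem with a moving target

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero-one laws of Cassels and Gallagher hold for every inhomogeneous shift, even one that varies arbitrarily with the denominator. The same is true of L. Li's zero-one laws for simultaneous and multiplicative approximation of systems of linear forms. More generally, the law holds for all targets of polynomial size and complexity, and it fails under any superpolynomial bound on the complexity. The method also proves the conjecture of Hauke and Ramírez that Khintchine's theorem holds with a moving target.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, $\lambda$ for Lebesgue measure, $|\cdot|$ for the supremum norm, and $\|\cdot\|$ for the distance to $\mathbb Z$. Given $\psi:\mathbb N\to[0,\infty)$ and a real sequence $\gamma=(\gamma_q)$, put
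$$E_q=\{x\in\mathbb T:\ |qx-a-\gamma_q|<\psi(q)\text{ for some }a\in\mathbb Z\}.$$
Define $E_q'$ in the same way with the restriction $\gcd(a,q)=1$. Let
$$W(\psi,\gamma)=\limsup E_q,\qquad W'(\psi,\gamma)=\limsup E'_q .$$

### Known results

For $\gamma=0$, Cassels [7] and Gallagher [8] proved that $W$ and $W'$, respectively, have measure $0$ or $1$. These laws were extended to systems of linear forms by Beresnevich and Velani [5], and to multiplicative approximation by Beresnevich, Haynes and Velani [4]. Li [14] allowed a different approximating function in each coordinate, treated three coprimality conditions in both settings, and showed that the measure is unchanged when the functions are multiplied by positive constants.

All these results are homogeneous. Their proofs use ergodic maps such as $x\mapsto sx$, which replace the shift $\gamma$ by $s\gamma$. For nonzero shifts the following is known.

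* Ramírez [18] proved zero-one laws for enlarged sets such as $\bigcup_{s}W'(\psi,s\gamma)$, with $\gamma$ constant.
* For a constant *rational* shift, $W$ satisfies a zero-one law. See Kim [13], who also treats linear forms. Beresnevich, Hauke and Velani [3] gave substitutes for a zero-one law under quasi-independence hypotheses.
* For $m$ forms in $n$ variables with $nm\ge2$, a constant shift and a single function $\psi(|\mathbf q|)$, the dichotomy follows from the Khintchine–Groshev theorem without monotonicity. That theorem was completed by Allen, Hauke-Treuer and Ramírez [2].
* As reported in [15], OpenAI [17] has announced that $\lambda(W)=1$ for every constant shift when $\sum\varphi(q)\psi(q)/q=\infty$. The corresponding statement for $W'$ is false [11, 12].

The inhomogeneous zero-one law itself is described as a well-known problem in [16]. It is recorded as open in November 2026 in [15, Remark 1.4], already for $W$ with a constant shift.

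For non-increasing $\psi$ with $\sum\psi(q)=\infty$, Hauke and Ramírez [10, Conjecture 2] conjectured that $\lambda(W(\psi,\gamma))=1$ for every sequence $\gamma$. The case of constant $\gamma$ is the classical theorem of Szüsz and Schmidt. Michaud and Ramírez [16] proved the conjecture when $\gamma$ takes finitely many values. They also proved it under an extra divergence condition, for which $\sum\psi(q)(\log q)^{-1/2-\varepsilon}=\infty$ suffices.

### New results

**Theorem A.** *For every $\psi$ and every real sequence $\gamma$, the sets $W(\psi,\gamma)$ and $W'(\psi,\gamma)$ have measure $0$ or $1$. More precisely, $\lambda(W(\psi,\gamma))$ is $0$ or $1$ according as*
$$\sum_{k\ge1}\lambda\Big(\bigcup_{2^{2^k}\le q<2^{2^{k+1}}}E_q\Big)$$
*converges or diverges. The same holds for $W'$, with $E_q'$ in place of $E_q$.*

For systems of linear forms, let $X\in[0,1]^{n\times m}$ have columns $X^{(1)},\dots,X^{(m)}$. Fix a family $\mathcal J$ of nonempty subsets of $\{1,\dots,m\}$. Call $(\mathbf q,\mathbf p)\in(\mathbb Z^n\setminus\{0\})\times\mathbb Z^m$ *admissible* if
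$$\gcd\big(q_1,\dots,q_n,(p_j)_{j\in J}\big)=1\qquad\text{for every }J\in\mathcal J.$$
The empty family, the family of singletons and the family $\{\{1,\dots,m\}\}$ give Li's free, locally coprime and globally coprime conditions.

**Theorem B.** *Let $\Psi,\Psi_1,\dots,\Psi_m:\mathbb Z^n\setminus\{0\}\to[0,\infty)$ and $b_1,\dots,b_m:\mathbb Z^n\setminus\{0\}\to\mathbb R$ be arbitrary. The set of $X$ for which*
$$|\mathbf qX^{(j)}+p_j+b_j(\mathbf q)|<\Psi_j(\mathbf q)\qquad(1\le j\le m)\tag{1}$$
*has infinitely many admissible solutions has measure $0$ or $1$. So does the corresponding set for*
$$\prod_{j=1}^m|\mathbf qX^{(j)}+p_j+b_j(\mathbf q)|<\Psi(\mathbf q).\tag{2}$$
*These measures are unchanged if $\Psi,\Psi_1,\dots,\Psi_m$ are multiplied by arbitrary positive constants.*

The main theorems of [14] are the case $b_1=\dots=b_m=0$.

The shape of the targets matters very little. Say that a Borel subset of $\mathbb R^m$ or $\mathbb T^m$ has *complexity at most $K$* if every line (or circle) parallel to a coordinate axis meets it in a union of at most $K$ connected sets. Convex Borel sets have complexity at most $1$, and complexity is subadditive under unions.

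**Theorem C.** *Let $\tau>0$. For each $\mathbf q\in\mathbb Z^n\setminus\{0\}$, let $T_{\mathbf q}\subset\mathbb R^m$ be a Borel set whose diameter and complexity are at most $(2|\mathbf q|)^\tau$. Then*
$$W(T)=\{X\in[0,1]^{n\times m}:\ \mathbf qX+\mathbf p\in T_{\mathbf q}\text{ for infinitely many admissible }(\mathbf q,\mathbf p)\}$$
*has measure $0$ or $1$.*

Proposition 4 below gives a criterion for which value occurs. The polynomial bound on the complexity is best possible.

**Theorem D.** *Let $0<\alpha<1$, and let $\omega:\mathbb N\to(0,\infty)$ tend to infinity, however slowly. There are sets $T_q\subset[0,1)$, each a union of at most $q^{\omega(q)}$ intervals, such that*
$$\{x\in[0,1):\ qx\in T_q+\mathbb Z\text{ for infinitely many }q\in\mathbb N\}$$
*differs from $(\alpha,1)$ by a null set.*

Finally, we prove the Hauke–Ramírez conjecture, even with coprime numerators.

**Theorem E.** *If $\psi$ is non-increasing and $\sum\psi(q)=\infty$, then $\lambda(W'(\psi,\gamma))=\lambda(W(\psi,\gamma))=1$ for every real sequence $\gamma$.*

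### Method

We prove the zero-one laws without estimating any overlap $\lambda(E_q\cap E_r)$. The union of the sets $E_q$ over multiples $q$ of $d$ has period $1/d$, so its Fourier coefficients are supported on multiples of $d$. We weight these unions by the von Mangoldt function $\Lambda(d)$ and use the identity $\sum_{d\mid r}\Lambda(d)=\log r$ twice. Applied to denominators, it bounds the first moment from below. Applied to frequencies, it bounds the variance from above.

Doubly exponential blocks are familiar from the homogeneous Duffin–Schaeffer problem; see [1]. The variance argument and the checksum construction for Theorem D were suggested by an analogy with the approximation of parity by DNF formulas, studied by Blais and Tan [6]. Lemma 5 is an approximate relative of Rogers' theorem on unions of residue classes [9, Chapter V]. The proofs use only textbook results.

## 2. Almost orthogonality of periodic sets

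Let $H_d=(d^{-1}\mathbb Z/\mathbb Z)^m\subset\mathbb T^m$. For $\xi\in\mathbb Z^m$, write $d\mid\xi$ if $d$ divides every coordinate of $\xi$.

**Lemma 1.** *For each $i$ in a countable index set, let $V_i\subset\mathbb T^m$ be an $H_{d_i}$-invariant set of complexity at most $K_i$. Let $w_i\ge0$ and $L_i\in\mathbb N$. Suppose that*
$$C_1=\sum_i w_iK_iL_i^{-1/2}<\infty,\qquad C_2=\sup_{\xi\in\mathbb Z^m\setminus\{0\}}\ \sum_{i:\ d_i\mid\xi,\ L_i\ge|\xi|}w_i<\infty .$$
*Let $I$ be a finite set of indices and put $M=\sum_{i\in I}w_i\lambda(V_i)$. Then for every measurable $Z\subset\mathbb T^m$,*
$$\Big|\sum_{i\in I}w_i\lambda(V_i\cap Z)-M\lambda(Z)\Big|\le\sqrt{C_2M}+\sqrt m\,C_1 .$$

*Proof.* Let $f_i$ be the indicator function of $V_i$. Split its Fourier series as
$$f_i=\lambda(V_i)+P_i+R_i,$$
where $P_i$ contains the frequencies $0<|\xi|\le L_i$ and $R_i$ those with $|\xi|>L_i$.

By invariance, $\widehat f_i(\xi)=0$ unless $d_i\mid\xi$. For each $\xi\ne0$, Cauchy–Schwarz therefore gives
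$$\Big|\sum_{i\in I}w_i\widehat P_i(\xi)\Big|^2\le C_2\sum_{i\in I}w_i|\widehat f_i(\xi)|^2 .$$
Summing over $\xi$ and using Parseval's identity, we get $\|\sum_{i\in I}w_iP_i\|_2^2\le C_2M$.

For $h\neq0$, the indicator of a union of at most $K$ arcs of $\mathbb T$ has $h$-th Fourier coefficient of modulus at most $K/(\pi|h|)$. Apply this in the $j$-th variable, and Parseval's identity in the others:
$$\sum_{\xi:\ |\xi_j|>L_i}|\widehat f_i(\xi)|^2\le\sum_{|h|>L_i}\frac{K_i^2}{\pi^2h^2}\le\frac{K_i^2}{L_i}.$$
Hence $\|R_i\|_2\le\sqrt m\,K_iL_i^{-1/2}$. By the triangle inequality,
$$\Big\|\sum_{i\in I}w_if_i-M\Big\|_2\le\sqrt{C_2M}+\sqrt m\,C_1.$$
Integrating over $Z$ completes the proof. ∎

The next proposition is the main step. It requires only approximate periodicity, which will accommodate the coprimality conditions.

**Proposition 2.** *Let $A\in\mathbb N$ and $N_k=2^{A2^k}$, and let $\varepsilon_k\ge0$ tend to $0$. For $k\ge1$, let $U_k\subset\mathbb T^m$ have complexity at most $N_k$. Suppose that for every $x\in U_k$ there is an integer $r$ with $2^{2^{k-1}}\le r\le N_k$ such that*
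$$\#\{t\in H_d:\ x+t\notin U_k\}\le\varepsilon_kd^m\tag{3}$$
*for every prime power $d\mid r$. Then $\lambda(\limsup U_k)$ is $0$ or $1$ according as $\sum\lambda(U_k)$ converges or diverges.*

*Proof.* The convergence case is the Borel–Cantelli lemma, so assume divergence.

For each prime power $d\le N_k$, let $V_{k,d}$ be the set of all $x\in\mathbb T^m$ satisfying (3). This set is $H_d$-invariant. Averaging over $H_d$ gives
$$\lambda(V_{k,d}\setminus U_k)\le\varepsilon_k\lambda(V_{k,d}).\tag{4}$$
On an axis-parallel circle, the left side of (3) is locally constant outside a set of at most $2N_kd^m$ points. Thus $V_{k,d}$ has complexity at most $4N_k^{m+1}$.

We apply Lemma 1 to the sets $V_{k,d}$, with
$$w_{k,d}=2^{-k}\Lambda(d),\qquad K_{k,d}=4N_k^{m+1},\qquad L_{k,d}=N_k^{2m+6}.$$
Since $\sum_{d\le N_k}\Lambda(d)\le N_k^2$, we have $C_1\le4$. Given $\xi\ne0$, let $k_0\geq1$ be least such that $N_{k_0}^{2m+6}\ge|\xi|$. The sum defining $C_2$ is at most
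$$\sum_{k\ge k_0}2^{-k}\sum_{d\mid\xi}\Lambda(d)\le2^{1-k_0}\log|\xi|\le2(2m+6)A\log2 .$$
So $C_2<\infty$.

Put $\mu_k=\sum_dw_{k,d}\lambda(V_{k,d})$. If $x\in U_k$ and $r$ is the associated integer, then
$$\sum_dw_{k,d}1_{V_{k,d}}(x)\ge2^{-k}\sum_{d\mid r}\Lambda(d)=2^{-k}\log r\ge\tfrac12\log2 .$$
Hence $\mu_k\ge\frac12(\log2)\lambda(U_k)$, and $M_l:=\sum_{k\le l}\mu_k\to\infty$.

Fix $k_1$ and let $Z=\mathbb T^m\setminus\bigcup_{k\ge k_1}U_k$. By Lemma 1 and (4),
$$M_l\lambda(Z)\le\sum_{k<k_1}\mu_k+\sum_{k_1\le k\le l}\varepsilon_k\mu_k+\sqrt{C_2M_l}+\sqrt m\,C_1 .$$
The right side is $o(M_l)$ as $l\to\infty$, so $\lambda(Z)=0$. Since $k_1$ was arbitrary, $\limsup U_k$ has full measure. ∎

## 3. Proofs of Theorems A, B and C

Let $(T_{\mathbf q})$ be as in Theorem C. Choose a set $\mathcal P$ containing exactly one of $\pm\mathbf v$ for each primitive $\mathbf v\in\mathbb Z^n$. Every $\mathbf q\neq0$ is uniquely of the form $h\mathbf v$ with $\mathbf v\in\mathcal P$ and $h\in\mathbb Z\setminus\{0\}$.

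Admissibility of $(h\mathbf v,\mathbf p)$ depends only on the residues of $\mathbf p$ modulo the primes dividing $h$. Hence the set
$$E(\mathbf v,h)=\{y\in\mathbb T^m:\ hy+\mathbf p\in T_{h\mathbf v}\text{ for some }\mathbf p\text{ with }(h\mathbf v,\mathbf p)\text{ admissible}\}$$
is well defined, independently of the lift of $y$ to $\mathbb R^m$. Put
$$U_k(\mathbf v)=\bigcup_{2^{2^k}\le|h|<2^{2^{k+1}}}E(\mathbf v,h),\qquad U(\mathbf v)=\bigcup_{h\ne0}E(\mathbf v,h).$$

**Lemma 3.** *For each $\mathbf v\in\mathcal P$, the sets $U_k(\mathbf v)$ satisfy the hypotheses of Proposition 2, with $\varepsilon_k=m/k$ and some $A=A(\mathbf v,m,\tau)\ge2$.*

*Proof.* We first bound the complexity. Let $D=(2|h\mathbf v|)^\tau$. An axis-parallel circle in $\mathbb T^m$ lifts to a family of parallel lines, at most $(D+1)^{m-1}$ of which meet $h^{-1}T_{h\mathbf v}$. So the image of $h^{-1}T_{h\mathbf v}$ in $\mathbb T^m$ has complexity at most $(D+1)^m$. The set $E(\mathbf v,h)$ is a union of at most $|h|^m$ translates of this image. Summing over $|h|<2^{2^{k+1}}$ shows that $U_k(\mathbf v)$ has complexity at most $2^{A2^k}$ for a suitable $A\geq 2$.

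Now let $y\in E(\mathbf v,h)$ with $2^{2^k}\le|h|<2^{2^{k+1}}$. Fix a lift of $y$ and a corresponding $\mathbf p$. Take
$$r=|h|\Big/\prod_{\ell\le k,\ \ell\mid h}\ell,$$
where $\ell$ runs over primes. Since $k!\le2^{2^{k-1}}$, we have $2^{2^{k-1}}\le r\le N_k$.

Let $d\mid r$ be a power of a prime $\ell$, and let $\mathbf a\in\{0,\dots,d-1\}^m$. Put $\mathbf p'=\mathbf p-(h/d)\mathbf a$. Then
$$h(y+\mathbf a/d)+\mathbf p'=hy+\mathbf p\in T_{h\mathbf v}.$$
So $y+\mathbf a/d\in E(\mathbf v,h)$ whenever $(h\mathbf v,\mathbf p')$ is admissible. Note that $\mathbf p'\equiv\mathbf p$ modulo every prime dividing $h/d$.

If $\ell\mid h/d$, these are all the primes dividing $h$, so every $\mathbf a$ gives an admissible pair.

If $\ell\nmid h/d$, then $\ell>k$ by the definition of $r$. Admissibility can then fail only if $\ell$ divides a coordinate of $\mathbf p'$. As $\mathbf a$ varies, $\mathbf p'$ is uniformly distributed modulo $\ell$. The proportion of failures is therefore at most $m/\ell<m/k$. This proves (3). ∎

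Theorem C follows from the next statement.

**Proposition 4.** *If all of the series*
$$\sum_{\mathbf v\in\mathcal P}\lambda(U(\mathbf v)),\qquad\sum_{k\ge1}\lambda(U_k(\mathbf v))\quad(\mathbf v\in\mathcal P)\tag{5}$$
*converge, then $\lambda(W(T))=0$. Otherwise $\lambda(W(T))=1$.*

*Proof.* The targets are bounded, so for given $X$ and $\mathbf q$ there are only finitely many solutions $\mathbf p$. Thus $X\in W(T)$ if and only if $\mathbf vX\in E(\mathbf v,h)$ for infinitely many pairs $(\mathbf v,h)$. That is,
$$W(T)=\{X:\mathbf vX\in U(\mathbf v)\text{ for infinitely many }\mathbf v\}\ \cup\ \bigcup_{\mathbf v\in\mathcal P}\{X:\mathbf vX\in\limsup_kU_k(\mathbf v)\}.$$

The map $X\mapsto\mathbf vX$ is a surjective homomorphism $\mathbb T^{n\times m}\to\mathbb T^m$, so it preserves measure. By Lemma 3 and Proposition 2, the set indexed by $\mathbf v$ in the last union has measure $0$ or $1$ according as $\sum_k\lambda(U_k(\mathbf v))$ converges or diverges.

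Distinct $\mathbf v,\mathbf v'\in\mathcal P$ are linearly independent, so $X\mapsto(\mathbf vX,\mathbf v'X)$ is a surjective homomorphism onto $\mathbb T^{2m}$. The events $\{\mathbf vX\in U(\mathbf v)\}$ are therefore pairwise independent. By the Borel–Cantelli lemmas for pairwise independent events, the first set has measure $0$ or $1$ according as $\sum_{\mathbf v}\lambda(U(\mathbf v))$ converges or diverges. ∎

**Proof of Theorem B.** Discard the null set of $X$ for which some $\mathbf qX^{(j)}+b_j(\mathbf q)$ is an integer. For the remaining $X$, each $\mathbf q$ gives only finitely many solutions of (1) or (2). So it matters only which $\mathbf q$ admit a solution.

Given a solution, change each $p_j$ by a multiple of $\gcd(\mathbf q)$ so as to minimise $|\mathbf qX^{(j)}+p_j+b_j(\mathbf q)|$. This preserves admissibility and the inequalities, and makes each of these quantities at most $|\mathbf q|$. We may therefore take $T_{\mathbf q}$ to be the intersection of the cube $\{z:\max_j|z_j+b_j(\mathbf q)|\le|\mathbf q|\}$ with
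$$\{z:|z_j+b_j(\mathbf q)|<\Psi_j(\mathbf q)\text{ for all }j\}\quad\text{or}\quad\Big\{z:\prod_j|z_j+b_j(\mathbf q)|<\Psi(\mathbf q)\Big\}.$$
This truncation does not change the sets $E(\mathbf v,h)$. The truncated targets have complexity at most $1$ and diameter at most $2|\mathbf q|$, so Theorem C gives the zero-one law.

For the last assertion we use the following fact. If $B_i$ are countably many balls in $\mathbb T$ and $\kappa\ge1$, then their concentric dilates satisfy
$$\lambda\Big(\bigcup\kappa B_i\Big)\le3\kappa\,\lambda\Big(\bigcup B_i\Big).\tag{6}$$
For a finite family, Vitali's lemma selects disjoint balls $\kappa B_i$ whose triples cover the union. The corresponding $B_i$ are also disjoint, which gives (6). The countable case follows by taking limits.

Now describe $E(\mathbf v,h)$ by the untruncated inequalities. In case (1), fix all coordinates of $y$ except $y_j$. The resulting fibre of $E(\mathbf v,h)$ is a countable union of balls, and replacing $\Psi_j$ by $\kappa\Psi_j$ dilates each ball by $\kappa$. In case (2), the same is true of almost every fibre in the first coordinate when $\Psi$ is replaced by $\kappa\Psi$.

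By (6) and Fubini's theorem, each term in (5) increases by a factor of at most $3\kappa$. So the convergence of each series is unaffected. Apply Proposition 4, changing one function at a time. Constants smaller than $1$ follow by reversing the comparison. ∎

**Proof of Theorem A.** Take $n=m=1$ and $\mathcal P=\{1\}$. Put $b_1(q)=-\gamma_q$ and $\Psi_1(q)=\psi(q)$ for $q>0$, and $b_1(q)=\Psi_1(q)=0$ for $q<0$. With the targets just constructed, $E(1,q)$ is $E_q$ if $\mathcal J=\emptyset$, and $E_q'$ if $\mathcal J=\{\{1\}\}$. Apply Lemma 3 and Proposition 2. ∎

## 4. Proof of Theorem D

Fix $\beta\in(\alpha,1)$, and regard $J=[0,\beta)$ and $J_0=[0,\beta-\alpha)$ as arcs of $\mathbb T$. Let $M\in\mathbb N$, and let $K$ be a large multiple of $M$.

**Step 1: a model on $\mathbb T\times\mathbb T^K$.** For $\phi\in\mathbb T^K$, define the checksum
$$\chi(\phi)=\sum_{j=1}^Kj\,1_J(\phi_j)\pmod M.$$
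Choose a residue $c$ with $\lambda\{\chi=c\}\le1/M$. For $1\le i\le K$ put
$$G_i=\Big\{(x,\phi):\ \phi_i-x\in J_0,\quad i+\sum_{j\ne i}j\,1_J(\phi_j)\equiv c\pmod M\Big\},$$
and let $G=\bigcup_iG_i$.

If $(x,\phi)\in G_i$ and $x\in[0,\alpha]$, then $\phi_i\in J$, so $\chi(\phi)=c$. Thus the part of $G$ lying over $[0,\alpha]$ has measure at most $1/M$.

If $x\in(\alpha,1)$, then $\rho(x):=\lambda((x+J_0)\setminus J)>0$. Call an index $i$ *good* if $\phi_i\in(x+J_0)\setminus J$. If some good index satisfies $i\equiv c-\chi(\phi)\pmod M$, then $(x,\phi)\in G_i$. The set of $\phi$ for which some residue class contains no good index has measure at most $M(1-\rho(x))^{K/M}$.

By dominated convergence, we can therefore fix $K$ so that
$$\lambda\big(G\,\triangle\,((\alpha,1)\times\mathbb T^K)\big)\le2/M.\tag{7}$$

**Step 2: transfer to $\mathbb T$.** For large $P$, choose distinct primes $q_1,\dots,q_K\in(P,2P]$, and let $Q$ be their product. By the Chinese remainder theorem, choose integers $\xi_i\in[Q^{2i},2Q^{2i})$ with
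$$\xi_i\equiv1\pmod{q_i},\qquad\xi_i\equiv0\pmod{q_j}\quad(j\ne i).$$
Let $\Phi(x)=(x,\xi_1x,\dots,\xi_Kx)$.

For any fixed nonzero integer vector $(n_0,\dots,n_K)$, we have $n_0+\sum_i n_i\xi_i\ne0$ once $P$ is large. By Weyl's criterion, the image of $\lambda$ under $\Phi$ converges weakly to Lebesgue measure on $\mathbb T^{K+1}$ as $P\to\infty$. The set in (7) has null boundary. Hence, for large $P$,
$$\lambda\big(\Phi^{-1}(G)\,\triangle\,(\alpha,1)\big)\le3/M.\tag{8}$$

Membership of $x$ in $\Phi^{-1}(G_i)$ depends only on whether $(\xi_i-1)x\in J_0$ and whether $\xi_jx\in J$ for each $j\ne i$. All these multipliers are divisible by $q_i$. Therefore
$$\Phi^{-1}(G_i)=\{x:q_ix\in T_{q_i}+\mathbb Z\},$$
where $T_{q_i}\subset[0,1)$ is a union of $O(KQ^{2K})$ intervals. Since $K$ is fixed and $Q\le(2P)^K$, this number is at most $q_i^{\omega(q_i)}$ for large $P$.

**Step 3: conclusion.** Carry out the construction for $M=2,4,8,\dots$, using disjoint sets of primes. Put $T_q=\emptyset$ for all unused $q$. By Borel–Cantelli, almost every $x$ lies in only finitely many of the symmetric differences in (8). So almost every $x\in(\alpha,1)$ hits infinitely many targets, and almost every $x\in[0,\alpha]$ hits only finitely many. ∎

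## 5. Proof of Theorem E

We use denominators $q=ps$, where $p$ is prime and $s\le p^{1/5}$. Lemma 1 handles the interaction between different primes $p$. For a fixed $p$, we need to know that arbitrarily shifted Farey fractions cannot mostly coincide.

**Lemma 5.** *There is an absolute constant $c>0$ with the following property. For every $M\in\mathbb N$ and all real $\theta_1,\dots,\theta_M$, the set*
$$\Big\{\frac{a+\theta_s}{s}:\ 1\le s\le M,\ \gcd(a,s)=1\Big\}\subset\mathbb T$$
*contains at least $cM^2$ points whose mutual distances are at least $\Delta=1/(5M^4)$.*

*Proof.* Let $\Gamma_s=\{x\in\mathbb T:sx=\theta_s\text{ in }\mathbb T\}$.

**Step 1: near-coincidences with a given common divisor.** Fix an integer $1\le g\le M$ and put $N=M/g$. For positive integers $v\le N$, let
$$D_v=\{y\in\mathbb T:vy=\theta_{gv}\text{ in }\mathbb T\}.$$
Multiplication by $g$ maps $\Gamma_{gv}$ onto $D_v$ and is $g$-to-one. Let $B_v$ be the set of $y\in D_v$ at distance less than $g\Delta$ from $D_u$ for some $u<v$ coprime to $v$. We claim that
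$$\sum_{v\le N}\#B_v\le2N^{7/4}.\tag{9}$$

For each $y\in B_v$, choose one such witness $u=u(v,y)$. Then
$$\|uy-\theta_{gu}\|<M\Delta.\tag{10}$$
For fixed $v$, the witness determines $y$. Indeed, if $y,y'\in B_v$ have the same witness $u$, then $\|u(y-y')\|<2M\Delta<1/v$. Since $y-y'\in v^{-1}\mathbb Z/\mathbb Z$ and $\gcd(u,v)=1$, this forces $y=y'$.

We count the triples $(v,y,y')$ with $y,y'\in B_v$. Let $e$ be the order of $y-y'$ in $\mathbb T$, so that $e\mid v$.

For a given $e$ there are at most $N/e$ choices of $v$, at most $N$ of $y$, and at most $e$ of $y'$. So at most $N^{5/2}$ triples have $e\le\sqrt N$.

Suppose now that $e>\sqrt N$, and let $u,u'$ be the witnesses of $y,y'$. The point $\zeta=uu'(y-y')$ has order exactly $e\le N$, because $\gcd(uu',v)=1$. By (10),
$$\|\zeta-(u'\theta_{gu}-u\theta_{gu'})\|<2M^2\Delta .$$
Distinct points of order at most $N$ are at distance at least $N^{-2}>4M^2\Delta$. Hence the pair $(u,u')$ determines $\zeta$, and therefore $e$. There are then at most $N/e<\sqrt N$ choices of $v$, and $(v,u,u')$ determines $y$ and $y'$. There are at most $N^2$ pairs $(u,u')$, so this case also gives at most $N^{5/2}$ triples.

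Thus $\sum_v(\#B_v)^2\le2N^{5/2}$, and (9) follows by Cauchy–Schwarz.

**Step 2: removing the near-coincidences.** Let $z$ be an integer and put $\sigma=\prod_{p\le z}(1-1/p)$. Since $\sigma\gg1/\log z$, we can fix $z$ so that $9z^{-1/4}\le\sigma/6$. Let $\mathcal S$ be the set of $s\le M$ with no prime factor $p\le z$. For large $M$ we have $\sum_{s\in\mathcal S}s\ge\sigma M^2/3$.

Consider all pairs $(s,x)$ with $s\in\mathcal S$ and $x=(a+\theta_s)/s\in\Gamma_s$. First discard those with $\gcd(a,s)>1$. Their number is at most
$$\sum_{p>z}\ \sum_{s\le M,\ p\mid s}\frac sp\le\frac{M^2}z .$$

Next discard $(s,x)$ if $x$ is at distance less than $\Delta$ from $\Gamma_r$ for some $r<s$. For such a pair, put $g=\gcd(r,s)$ and $v=s/g$. Then $gx\in B_v$, where $B_v$ is defined using this $g$. Also $v>1$ divides $s$, so $v>z$ and $g<M/z$. By (9), the number of these pairs is at most
$$\sum_{g\le M/z}2g(M/g)^{7/4}\le8M^2z^{-1/4}.$$

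At least $\sigma M^2/6$ pairs remain. Their points are at mutual distances at least $\Delta$: for different $s$ by construction, and for equal $s$ because $1/s\ge\Delta$. Decreasing $c$ takes care of the finitely many small $M$. ∎

**Proof of Theorem E.** By Cauchy condensation, $\sum\min(\psi(q),1/q)$ still diverges. So we may assume that $\psi(q)\le1/q$.

For a prime $p$, let $Y_p\subset\mathbb T$ be the union of the open arcs with
$$\text{centre }\ \frac{a+\gamma_{ps}}s\quad\text{and radius }\ \frac{\psi(ps)}s\qquad(s\le p^{1/5},\ \gcd(a,s)=1).$$
Put $V_p=\{x\in\mathbb T:px\in Y_p\}$. Then $\lambda(V_p)=\lambda(Y_p)$, and $x\in V_p$ exactly when
$$|psx-a-\gamma_{ps}|<\psi(ps)\quad\text{for some }s\le p^{1/5}\text{ and some }a\text{ coprime to }s.\tag{11}$$

**Step 1: $\sum_p\lambda(V_p)$ diverges.** Let $c$ be the constant of Lemma 5, and fix an integer $R\ge10$ with $2R^{-2}\le c/2$. For each $j\ge1$ with $R^{5j}\le p$, apply Lemma 5 with $M=R^j$ and $\theta_s=\gamma_{ps}$. This gives at least $cR^{2j}$ centres separated by $\Delta_j=R^{-4j}/5$.

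Around each of these centres take the open arc of radius $\psi(pR^j)/R^j$, and call it an arc of level $j$. By monotonicity of $\psi$, these arcs lie in $Y_p$.

Every arc of level at most $j$ has radius at most $1/p\le R^{-5j}\le\Delta_j/2$. In particular, the arcs of level $j$ are disjoint. The arcs of lower levels have at most $\sum_{s\le R^{j-1}}s\le R^{2j-2}$ distinct centres. Each of these is at distance less than $\Delta_j$ from at most two centres of level $j$. So at least
$$cR^{2j}-2R^{2j-2}\ge\tfrac c2R^{2j}$$
arcs of level $j$ miss all arcs of lower levels. It follows that
$$\lambda(V_p)\ge c\sum_{j\ge1:\ R^{5j}\le p}R^j\psi(pR^j).$$

By Chebyshev's estimates, there are $\gg R^i/i$ primes in $(R^{i-1},R^i]$. Hence
$$\sum_p\lambda(V_p)\gg\sum_{j\ge1}\sum_{i>5j}\frac{R^{i+j}\psi(R^{i+j})}{i}\ge\sum_{l\ge7}\frac{\#\{j\ge1:6j<l\}}l\,R^l\psi(R^l).$$
The last series diverges, again by condensation.

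**Step 2: almost every $x$ lies in infinitely many $V_p$.** The set $V_p$ is $H_p$-invariant and has complexity at most $p^2$. Apply Lemma 1 with $m=1$, $w_p=1$, $K_p=p^2$ and $L_p=p^8$. Then $C_1=\sum_pp^{-2}<1$. Also $C_2\le8$, because a nonzero integer $\xi$ has at most eight prime factors $p\ge|\xi|^{1/8}$.

Fix $p_0$, and put $Z=\mathbb T\setminus\bigcup_{p\ge p_0}V_p$ and $M_l=\sum_{p\le l}\lambda(V_p)$. Lemma 1 gives
$$M_l\lambda(Z)\le p_0+\sqrt{8M_l}+1.$$
Since $M_l\to\infty$, we get $\lambda(Z)=0$. So for almost every $x$, (11) holds for infinitely many primes $p$.

**Step 3: coprimality.** For given $p$ and $s$, the set of $x$ satisfying the inequality in (11) with some $a$ divisible by $p$ has measure at most $2\psi(ps)/p\le2p^{-2}$. These bounds are summable over all $p$ and all $s\le p^{1/5}$. By Borel–Cantelli, almost every $x$ has only finitely many such solutions. All other solutions of (11) satisfy $\gcd(a,ps)=1$. Hence $\lambda(W'(\psi,\gamma))=1$, and so $\lambda(W(\psi,\gamma))=1$ as well. ∎
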